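\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\CHM}{CHM}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\cl}{cl}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\Pry}{\mathsf{P}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
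\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Fc}{\mathcal{F}}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\numberwithin{equation}{subsection}
\begin{document}

\title{Motivic mirror symmetry for Higgs bundles, prime by prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the coefficient rings for which the moduli spaces of twisted $\SL_n$ and $\PGL_n$-Higgs bundles have the same (stringy) Chow motive. If $n$ is invertible in the ring, the two motives are isomorphic, even relative to the Hitchin base. If it is not, their classes in the Grothendieck ring differ for a very general complex curve of any genus $g\geq 2$. In particular, mirror symmetry fails in the Grothendieck ring of varieties. At a prime $\ell$ dividing $n$, we show that the part of the endoscopic decomposition of order prime to $\ell$ remains valid.
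\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The aim of this paper is to find out how much of the motivic form of the Hausel--Thaddeus conjecture \cite{HT} remains true with integral coefficients.

\subsection{Reminders on topological and motivic mirror symmetry}
Let $n\geq 2$, let $k$ be an algebraically closed field in which $n$ is invertible, and let $C$ be a smooth connected projective curve of genus $g\geq 2$ over $k$. Given a line bundle $L$ of degree $d$ prime to $n$, write $\M^L$ for the moduli space of stable Higgs bundles of rank $n$, determinant $L$ and trace zero. It is smooth, and projective over the Hitchin base $\A$. The group $\Gamma=\Pic(C)[n]$ acts on it by tensor product, and $[\M^L/\Gamma]$ is the moduli stack of stable $\PGL_n$-Higgs bundles of degree $d$.

Hausel and Thaddeus predicted that the Hodge numbers of $\M^L$ agree with the stringy Hodge numbers of $[\M^L/\Gamma]$, twisted by a gerbe. Groechenig, Wyss and Ziegler \cite{GWZ} proved this by $p$-adic integration, and Maulik and Shen \cite{MS} found a second proof using perverse sheaves. Loeser and Wyss \cite{LW} lifted the identity to a localization of the Grothendieck ring of Chow motives with coefficients in a cyclotomic field. Hoskins and Pepin Lehalleur \cite{HPL} then obtained an isomorphism of motives over $k$ with coefficients in $\BQ(\mu_n)$, and asked whether it holds over $\A$. For $\GL_n$, the independence of $d$ over the Hitchin base was shown by Maulik, Shen and Yin \cite{MSY}, again with rational coefficients. Integrally, Groechenig and Shen \cite{GS} proved a duality in topological $K$-theory, and observed that it has no analogue in orbifold cohomology with coefficients in $\BZ$.

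\subsection{Stringy motives}\label{stringy}
Let $s$ be a divisor of $n$ prime to $n/s$, and let $\Gamma_s=\Pic(C)[s]$. The decomposition $\Gamma=\Gamma_s\oplus\Gamma_{n/s}$ is orthogonal for the Weil pairing $\langle\cdot,\cdot\rangle$. For a cyclic subgroup $H\subset\Gamma_s$ we denote by $H^\perp\subset\Gamma$ its orthogonal and by $\M^{L,H}\subset \M^L$ its fixed locus. The latter has codimension $2\delta_H$, where
\[\delta_H=n\,(n-n/|H|)\,(g-1).\]
Let $e_H\in\BZ[1/s][\Gamma_s]$ be the sum of the idempotents attached to the characters $\langle\gamma,\cdot\rangle$ of $\Gamma_s$, for $\gamma$ running through the generators of $H$.

We write $\h(X)$ for the motive of $X$ in the category $\CHM(\A,\BZ[1/s])$ of Chow motives over $\A$, and $\{j\}$ for the twist by the $j$-th power of the Lefschetz motive. The twisted stringy motive of $[\M^L/\Gamma_s]$ is
\[\h_{\mathrm{st}}([\M^L/\Gamma_s])=\bigoplus_{H\subset\Gamma_s\text{ cyclic}}e_H\h(\M^{L,H})\{\delta_H\}.\]
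For $s=n$ this is the sum over $\gamma\in\Gamma$ of \cite{LW,HPL}, with the terms grouped according to the subgroup generated by $\gamma$.

For $s=n$, M\"obius inversion expresses $e_H$ as an integral combination of the averages over the groups $H'^\perp$, with $H'\subset H$. So the stringy class has a natural lift to the Grothendieck ring of varieties, namely
\[[\M^L/\Gamma]_{\mathrm{st}}=\sum_{H\subset\Gamma\text{ cyclic}}\BL^{\delta_H}\sum_{H'\subset H}\mu(|H/H'|)\,[\M^{L,H}/H'^\perp]\in K_0(\Var_k).\]

\subsection{The main results}
\begin{theorem}\label{main}
Let $L$ and $L'$ be line bundles on $C$ of degrees prime to $n$.
\begin{enumerate}
\item Let $s$ be a divisor of $n$ prime to $n/s$. For each cyclic subgroup $H\subset\Gamma_s$ there is a $\Gamma$-equivariant isomorphism
\[e_H\h(\M^L)\cong e_H\h(\M^{L,H})\{\delta_H\}\quad\text{in }\CHM(\A,\BZ[1/s]).\]
Consequently $\h(\M^L)\cong\h_{\mathrm{st}}([\M^L/\Gamma_s])$ in this category.
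\item There is an isomorphism $\h(\M^L)\cong\h_{\mathrm{st}}([\M^{L'}/\Gamma])$ in $\CHM(\A,\BZ[1/n])$.
\end{enumerate}
\end{theorem}

The mirror symmetry theorems of \cite{LW} and \cite{HPL} follow from (2) by extending the coefficients and pushing forward to a point. Part (1) has content at every prime $\ell$, including those that divide $n$. Taking for $s$ the prime-to-$\ell$ part of $n$, it describes each block of $\BZ_{(\ell)}[\Gamma]$ in the motive of $\M^L$, and thus in its Chow groups, torsion included.

The $\ell$-part of $\Gamma$ cannot be treated in the same way at $\ell$. For a commutative ring $R$, let $K_0(\CHM(\BC,R))_{\mathrm{loc}}$ be the Grothendieck ring of Chow motives over $\BC$ with coefficients in $R$, with all $\BL^i-1$, $i>0$, inverted as in \cite{LW}.

\begin{theorem}\label{sharp}
Let $C$ be a very general complex curve of genus $g\geq2$ and let $R$ be a commutative ring. The classes $[\M^L]$ and $[\M^{L'}/\Gamma]_{\mathrm{st}}$ have the same image in $K_0(\CHM(\BC,R))_{\mathrm{loc}}$ if and only if $n$ is invertible in $R$. In particular they are distinct in $K_0(\Var_\BC)$, even after inverting $\BL$ and all $\BL^i-1$.
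\end{theorem}

\subsection{Strategy of proof}
The decomposition theorem and the conservativity of realizations on abelian motives, used in \cite{MS,HPL}, are not available with our coefficients. We work with algebraic cycles instead.

As in \cite{MS}, we first replace the canonical bundle by a line bundle of large degree, and come back by means of vanishing cycles. The isomorphism is then the closure of the endoscopic correspondence of Ng\^o and Yun \cite{Ngo,Yun}. In place of the support theorems of \cite{Ngo,CL,dC} we use the fact that a subvariety with trivial normal bundle has zero self-intersection. Over integral spectral curves this is close in spirit to the higher discriminants of Migliorini and Shende \cite{MiS}. Over the rest of the base we deform the residues of the Higgs field, an idea taken from \cite{HMMS,MSY}. A twisted form of the Grothendieck--Springer resolution lets us do so without introducing denominators.

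This leaves finitely many non-closed points of $\A$, where the spectral curve is nodal. There the correspondence is controlled by operators $1-\tau$, with $\tau$ a translation. An integral nilpotence lemma for zero-cycles shows that they are invertible.

For Theorem \ref{sharp} we distinguish classes by integral Hodge structures, following Ekedahl \cite{Ek}. The maximal abelian \'etale cover of $C$ of exponent $n$ is a component of the fixed locus of $\BG_m$ in $\M^L$. We show that its first cohomology lattice cannot be assembled from pieces that each come from a single cyclic cover.

\subsection{Organization of the paper}
Section \ref{sec2} contains three general results on relative Chow motives. In Section \ref{sec3} we recall the geometry of the fixed loci and reduce Theorem \ref{main} to twists of large degree. That case is proved in Section \ref{sec4}. Section \ref{sec5} contains the proof of Theorem \ref{sharp}.

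\section{Reminders and complements on Chow motives}\label{sec2}
From now on $k$ has characteristic zero, except at the end of \ref{deduce}. In this section $A$ is a quasi-projective variety, and Chow groups have coefficients in a subring $R$ of $\BQ$.

\subsection{Relative Chow motives}
The category $\CHM(A,R)$ of Corti and Hanamura \cite{CH} is the idempotent completion of the category of symbols $\h(X)\{i\}$, where $X$ is smooth over $k$ and projective over $A$, with
\[\Hom(\h(X)\{i\},\h(Y)\{j\})=\CH_{\dim X+i-j}(X\times_AY).\]
Composition is defined by the refined Gysin map of the diagonal. The definition makes sense in any characteristic.

A morphism is \emph{supported over} a closed subset $B\subset A$ if it comes from $X\times_AY\times_AB$. Equivalently, it vanishes over $A\setminus B$. Every morphism defined over an open subset extends to $A$.

The formula for composition also lets a morphism $w$ act as a map $\CH_*(X\times_AT)\to\CH_*(Y\times_AT)$, for any $A$-scheme $T$ of finite type. This action is compatible with composition, with proper push-forward in $T$, and with restriction to open subsets of $T$. Passing to the limit, we may take $T$ of finite type over the residue field $k(a)$ of a point $a\in A$. A morphism between direct summands is \emph{bijective at $a$} if it induces bijections between the corresponding summands of these groups for all such $T$.

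\subsection{A criterion for isomorphisms}
\begin{definition}\label{negl}
A point $a\in A$ is \emph{negligible for $X$} if the following holds after replacing $A$ by a neighbourhood of $a$. There are a smooth variety $\widetilde X$, a morphism $\widetilde X\to X$, and a smooth closed subvariety $\widetilde X_0\subset\widetilde X$ with trivial normal bundle of positive rank, such that
\begin{enumerate}
\item $\widetilde X_0$ contains the preimage of $\overline{\{a\}}$, as a set;
\item $\widetilde X_0\to X$ is projective, and every field-valued point of $X$ above $\overline{\{a\}}$ lifts to $\widetilde X_0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{square}
If $a$ is negligible for $X$ and $u\in\End(\h(X))$ is supported over $\overline{\{a\}}$, then $u^2=0$ over a neighbourhood of $a$.
\end{lemma}
\begin{proof}
Let $\rho:\widetilde X_0\to X$ be the given map. By (2), $u$ is the push-forward of a class $u_1$ on $\widetilde X_0\times_AX$, that is, $u=u_1\circ\rho^*$. The class $\rho^*\circ u$ is obtained by pulling $u$ back to $X\times_A\widetilde X$ and then to $X\times_A\widetilde X_0$. By (1), the first pull-back is supported on $X\times_A\widetilde X_0$. The second one is therefore zero, by the self-intersection formula \cite[6.3]{Fu}.
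\end{proof}

\begin{proposition}\label{criterion}
Let $w:N\to K$ be a morphism between direct summands of $\h(X)\{i\}$ and $\h(Y)\{j\}$. Assume that for each $a\in A$, either $a$ is negligible for both $X$ and $Y$, or $w$ is bijective at $a$. Then $w$ is an isomorphism.
\end{proposition}
\begin{proof}
If $v_1,v_2:K\to N$ are left inverses of $w$ over open sets $U_1,U_2$, then $(1-v_1w)(1-v_2w)$ vanishes over $U_1\cup U_2$ and has the form $1-vw$. The same applies to right inverses. Hence there is a largest open set $U$ over which $w$ is invertible.

Suppose that $U\neq A$, and let $a$ be a generic point of the complement. We show that $w$ is invertible near $a$, which is a contradiction. We may shrink $A$ around $a$ at will, so assume that $A\setminus U$ is $B=\overline{\{a\}}$. Extend the inverse of $w$ over $U$ to a morphism $v$. Then $1-wv$ and $1-vw$ are supported over $B$. If $a$ is negligible, they have square zero by Lemma \ref{square}, and we are done.

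Suppose now that $w$ is bijective at $a$. Surjectivity for $T=Y_a$ gives $1-wv=wv'$ near $a$, with $v'$ supported over $B$. Replacing $v$ by $v+v'$ we get $wv=1$. Then $u=1-vw$ is an idempotent supported over $B$, and $wu=0$. Lift $u$ to a class $\tilde u$ on $X\times_AX\times_AB$. The class $u(\tilde u)$ is killed by $w$, so it vanishes near $a$ by injectivity for $T=X_a$. Its push-forward is $u^2=u$, hence $u=0$.
\end{proof}

\subsection{Translations}
The next lemma is an integral relative of Bloch's theorem on Pontryagin products \cite{Bl}, valid over non-closed fields.

\begin{lemma}\label{nil}
Let $P$ be a connected commutative algebraic group over a field $F$ of characteristic zero, acting on a scheme $V$ of finite type. A zero-cycle $\alpha$ of degree zero on $P$ acts nilpotently on $\CH_*(V)$.
\end{lemma}
\begin{proof}
Let $H_0$ denote zero-cycles modulo finite correspondences from $\BA^1$. By homotopy invariance of Chow groups, the action factors through the Pontryagin ring $H_0(P)$. We may assume $\dim P>0$. By Bertini's theorem there is a smooth geometrically connected affine curve $U\subset P$ containing the origin $o$ and the support of $\alpha$. The sum map $U^N\to P$ factors through the quotient $\sigma:U^N\to U^{(N)}$ by the symmetric group. It suffices to show that $\alpha_N=\sigma_*(\alpha^{\times N})$ vanishes in $H_0(U^{(N)})$ for large $N$.

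Let $\iota:U^{(N-1)}\to U^{(N)}$ be the addition of $o$. It is surjective on $H_0$ for large $N$. Indeed, let $E$ be an effective divisor of degree $N$ on $U$, defined over a finite extension of $F$ and not containing $o$. By Riemann--Roch on the compactification $\overline U$, there is $\varphi\in H^0(\Oc(E))$ with $\varphi=1$ on $\overline U\setminus U$ and $\varphi(o)=0$. The family $E+\mathrm{div}(1-t+t\varphi)$, $t\in\BA^1$, joins $E$ to a divisor containing $o$.

The finite flat maps $U^{(j)}\times U^{(N-j)}\to U^{(N)}$ define a finite correspondence from $U^{(N)}$ to itself,
\[\Pi:\ [x_1+\dots+x_N]\longmapsto\sum_{I\subset\{1,\dots,N\}}(-1)^{|I|}\Bigl[\,|I|\,o+\sum_{i\notin I}x_i\Bigr].\]
It satisfies $\Pi\circ\sigma=\sigma\circ(\mathrm{id}-o)^{\times N}$, where $o$ also denotes the constant map. Hence $\Pi(\alpha_N)=\alpha_N$. Moreover $\Pi\circ\iota=0$, since this identity of cycles can be checked after composition with $U^{N-1}\to U^{(N-1)}$. As $\alpha_N$ lies in the image of $\iota$, it is zero.
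\end{proof}

\subsection{Quadratic singularities}
Let $f$ be a function on $A$, and let $X$ be smooth over $k$ and projective over $A$. Let $Y\subset X_1\subset X$ be smooth closed subvarieties on which $f$ vanishes. We call $(X,X_1,Y)$ \emph{hyperbolic of rank $N$} if $f$ is smooth on $X\setminus Y$ and if, Zariski locally near $Y$, there is a smooth map $(x,y):X\to\BA^N\times\BA^N$ with
\[f=\textstyle\sum x_iy_i,\qquad X_1=\{x=0\},\qquad Y=\{x=y=0\}.\]
The following statement is an integral form of the vanishing cycle argument of \cite[Section 4]{MS} and \cite{HPL}.

\begin{proposition}\label{quadratic}
Let $(X,X_1,Y)$ and $(X',X'_1,Y')$ be hyperbolic of ranks $N$ and $N'$. Let a finite abelian group $\Gamma$ act on both triples over $A$, and let $e\in R[\Gamma]$ be an idempotent. An isomorphism $e\h(X)\cong e\h(X')\{j\}$ induces an isomorphism $e\h(Y)\cong e\h(Y')\{j+N'-N\}$, which is $\Gamma$-equivariant if the first one is.
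\end{proposition}
\begin{proof}
We use the categories $\DM(-,R)$ of cdh-motives and their six operations \cite{CD}, with $\{j\}=(j)[2j]$. Sending $h:X\to A$ to $h_*\one\{\dim X\}$ embeds $\CHM(A,R)$ fully faithfully in $\DM(A,R)$, and $\Hom(K,K'[1])=0$ for $K,K'$ in the image. This is proved in \cite{Jin}. The proof uses only the six operations, purity, and the comparison of Borel--Moore motivic homology with Chow groups, all of which hold integrally in characteristic zero \cite{CD}.

For a scheme $S$ over $A$, let $p:S\times\BG_m\to S$ be the projection and $t$ the coordinate on $\BG_m$. Let $v$ be the inclusion of $\{f\neq t\}$ in $S\times\BG_m$, and $i$ the inclusion of $\{f=0\}$ in $S$. The functor
\[\Phi=i^*p_*v_!v^*p^*\]
commutes with proper push-forward and smooth pull-back. Put $\BH=\one\oplus\one(-1)[-1]$, so that $p_*\one=\BH$. Then $\Phi(\one)$ is the fibre of $\BH\to i^*u_*\one$, where $u$ is the inclusion of $\{f\neq0\}$. By purity it vanishes where $f$ is smooth. Thus $\Phi(\one_X)$ is supported on $Y$.

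The smooth closed subvariety $X_1\times\BG_m$ of $X\times\BG_m$ lies in $\{f\neq t\}$. Purity therefore gives, near $Y$, a morphism
\[\theta:\one_{X_1}\{-N\}\otimes\BH\longrightarrow p_*v_!\one .\]
We claim that its restriction to $Y$ is an isomorphism. By smooth base change we may take $X=\BA^N\times\BA^N$. Both sides are then equivariant for scaling. By Springer's contraction lemma (see \cite[Section 7]{SW}), their restrictions to the origin coincide with their direct images to the point. The direct image of the cone of $\theta$ is the fibre of the restriction map from the cohomological motive of $(X\setminus X_1)\times\BG_m$ to that of $\{\sum x_iy_i=t\}$. Both varieties are affine bundles over $(\BA^N\setminus0)\times\BG_m$ through $(x,t)$. This proves the claim.

We obtain an isomorphism $\Phi(\h(X))\cong\h(Y)\{N\}\otimes\BH$. It is $\Gamma$-equivariant because $\theta$ is canonical. With $K=e\h(Y)\{N\}$ and $K'=e\h(Y')\{j+N'\}$, the hypothesis now gives
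\[K\oplus K\{-1\}[1]\cong K'\oplus K'\{-1\}[1].\]
This isomorphism and its inverse are triangular, by the vanishing recalled above. Their diagonal entries give $K\cong K'$.
\end{proof}

\section{Higgs bundles and an integral version of mirror symmetry}\label{sec3}

\subsection{Higgs bundles on cyclic covers}\label{covers}
We allow the Higgs field to be twisted by a line bundle $D$, with $D=K_C$ or $\deg D>2g-2$. We add a subscript $D$ to the notation when needed. The material of this paragraph can be found in \cite[Section 7]{HT} and \cite[Section 1]{MS}.

Let $H\subset\Gamma$ be cyclic of order $m$, and put
\[r=n/m,\qquad\delta_H=n(n-r)\deg D/2.\]
Let $\pi:C'\to C$ be the connected cyclic \'etale cover of degree $m$ on which $H$ becomes trivial, and let $G$ be its Galois group. Denote by $\M^L(\pi)$ the moduli space of stable $\pi^*D$-twisted Higgs bundles $(E,\theta)$ of rank $r$ on $C'$ with $\det\pi_*E\cong L$ and $\tr\pi_*\theta=0$. It carries a universal family and is projective over its Hitchin base $\A(\pi)$, an affine space which is finite over $\A$. The group $G$ acts freely on $\M^L(\pi)$, and $\pi_*$ identifies the quotient with $\M^{L,H}$. For $H=0$ we recover $\M^L$.

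The kernel of $\Nm:\Pic(C')\to\Pic(C)$ has group of components $G$. The class map $\cl:\ker(\Nm)\to G$ sends $\Oc(\sigma y-y)$ to $\sigma$, for all $y\in C'$ and $\sigma\in G$. For $\beta\in\Gamma$ we set $\cl(\beta)=\cl(\pi^*\beta^r)$. This identifies $\Gamma/H^\perp$ with $G$.

The determinant of $E$ lies in a torsor under $\ker(\Nm)$. The components of this torsor cut $\M^L(\pi)$ into $m$ open and closed pieces. An element $\beta\in\Gamma$ permutes the pieces through $\cl(\beta)$, and $\sigma\in G$ permutes them through $\sigma^d$. As $d$ is prime to $m$, each piece maps isomorphically onto $\M^{L,H}$.

Let $Q$ be an effective divisor on $C$ with $D(-Q)=K_C$ or $\deg D(-Q)>2g-2$, and trivialize $D$ on $Q$. Let $\mathfrak r_Q$ be the space of $r\times r$ matrices over $\Oc_{\pi^{-1}Q}$ whose trace down to $\Oc_Q$ is zero.

\begin{lemma}[{cf.\ \cite[Proposition 4.1]{MS}}]\label{polar}
Restriction of the Higgs field to $\pi^{-1}Q$ defines a smooth morphism $\M^L(\pi)\to[\mathfrak r_Q/\GL_r(\Oc_{\pi^{-1}Q})]$.
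\end{lemma}
\begin{proof}
Let $\mathcal E$ be the trace-free part of $\pi_*\mathcal End(E)$. The obstructions lie in the second hypercohomology of $[\mathcal E(-Q)\to\mathcal E\otimes D(-Q)]$. This group is dual to the space of trace-free morphisms of Higgs bundles $E\to E\otimes\pi^*(K_C\otimes D^{-1}(Q))$, which vanishes by stability.
\end{proof}

\subsection{Spectral curves and Prym varieties}\label{prym}
A point $a\in\A$ defines a spectral curve $\Sigma_a$ in the total space of $D$, and a point $a'\in\A(\pi)$ defines a curve $\Sigma'_{a'}$ in that of $\pi^*D$. If the curve is geometrically integral, the Hitchin fibre parametrizes the torsion-free sheaves of rank one whose direct image on $C$ has determinant $L$. For $\deg D>2g-2$, Riemann--Roch and adjunction give
\begin{equation}\label{dims}
\dim\A-\dim\A(\pi)=p_a(\Sigma)-p_a(\Sigma')=\delta_H.
\end{equation}

Let $\Sigma$ be a geometrically integral curve over an extension of $k$, finite of degree $n$ over $C$, with normalization $\widetilde\Sigma$. Let $\Pry(\Sigma)$ be the kernel of the norm $\Pic(\Sigma)\to\Pic(C)$. Let $B(\Sigma)\subset\Gamma$ be the group of line bundles that become geometrically trivial on $\widetilde\Sigma$. Pull-back induces an isomorphism
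\begin{equation}\label{components}
\Gamma/B(\Sigma)^\perp\cong\pi_0(\Pry(\Sigma)),
\end{equation}
see \cite[Theorem 1.1]{HP}. Over $\BC$, both sides are the cokernel of $H_1(\widetilde\Sigma,\BZ)\to H_1(C,\BZ)$.

Given a zero-cycle $\alpha$ on $\Pry(\Sigma)$, choose $\bar\alpha\in\BZ[\Gamma]$ having the same degree as $\alpha$ on each component. By Lemma \ref{nil}, $\alpha-\bar\alpha$ acts nilpotently on the Chow groups of any $\Pry(\Sigma)$-scheme $V$. This gives the first part of the following lemma, in which $H\subset\Gamma_s$ and $R=\BZ[1/s]$.

\begin{lemma}\label{unit}
If $\bar\alpha$ is a unit of $e_HR[\Gamma]$, then $\alpha$ acts bijectively on $e_H\CH_*(V)$. For $\beta\in\Gamma\setminus H^\perp$, the element $1-\beta$ is a unit of $e_HR[\Gamma]$.
\end{lemma}
\begin{proof}
The element $1-\beta$ divides $1-\beta^{n/s}$, and $\beta^{n/s}$ lies in $\Gamma_s\setminus H^\perp$. Its image in $e_HR[\Gamma_s]\cong R[\zeta_m]$ is an $m$-th root of unity $\zeta\neq1$, and $1-\zeta$ divides $m$.
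\end{proof}

\subsection{The statement for large twists}
\begin{theorem}\label{large}
Assume that $\deg D$ is even and at least $4g-2$. Let $H\subset\Gamma_s$ be cyclic.
\begin{enumerate}
\item There is a $\Gamma$-equivariant isomorphism $e_H\h(\M^L_D)\cong e_H\h(\M_D^{L,H})\{\delta_H\}$ in the category $\CHM(\A_D,\BZ[1/s])$.
\item If $s=n$, then $e_H\h(\M_D^{L,H})\cong e_H\h(\M_D^{L',H})$ in the same category.
\end{enumerate}
\end{theorem}

This is proved in Section \ref{sec4}.

\subsection{Proof of Theorem \ref{main}}\label{deduce}
We have $\sum_He_H=1$. So it is enough to obtain the two assertions of Theorem \ref{large} for $D=K_C$. Fix a point $x\in C$. They hold for $D=K_C(2jx)$ with $j\geq g$. We show that, for $j\geq1$, they pass from $D=K_C(2jx)$ to $D(-2x)$.

Choose a local coordinate $t$ at $x$ and a local trivialization of $D$. The coefficient of $t$ in $\frac12\tr(\theta^2)$ is a function $f$ on $\A_D$. Write an element of $\mathfrak r_{2x}$ as $\theta_0+t\theta_1$ with $\theta_i\in\mathfrak r_x$. On $\M^L_D(\pi)$, the function $f$ is the pull-back of the trace pairing $\tr(\theta_0\theta_1)$, which is perfect. By Lemma \ref{polar}, $f$ is smooth where $(\theta_0,\theta_1)\neq0$. Near the remaining points, a Zariski local trivialization of the universal bundle along $\pi^{-1}(2x)$ gives a map to $\mathfrak r_{2x}$. This map is smooth above the origin, since the origin is fixed by the group. As $\M^{L,H}$ is a piece of $\M^L(\pi)$, the triple
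\[\bigl(\M_D^{L,H},\ \M_{D(-x)}^{L,H},\ \M_{D(-2x)}^{L,H}\bigr)\]
is hyperbolic of rank $nr-1$. For the trivial subgroup the rank is $n^2-1$. The difference $n(n-r)$ is exactly the amount by which $\delta_H$ drops. Proposition \ref{quadratic} therefore gives the induction step. This proves the theorem in characteristic zero.

If $k$ has characteristic $p\nmid n$ we specialize, as in \cite{HPL}. Lift $C$, $L$ and $L'$ to the Witt ring $W(k)$. The group $\Gamma$ lifts to a constant group. The relative moduli spaces exist and are projective over the relative Hitchin base \cite{La}. They are smooth over $W(k)$ by the computation in Lemma \ref{polar} with $Q=0$, and so are the fixed loci, since $p\nmid|\Gamma|$. Our isomorphisms on the geometric generic fibre, their inverses and the relations between them are defined over a finite extension of the fraction field. Specialization of cycles commutes with products, refined Gysin maps and proper push-forward \cite[20.3]{Fu}. Hence it preserves composition, and yields the isomorphisms over $k$.\qed

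\section{Proof of Theorem \ref{large}}\label{sec4}
Throughout this section $D$ is as in Theorem \ref{large}. The bundle $D\otimes K_C^{-1}$ is globally generated, so we can write $D=K_C(Q)$ with $Q$ reduced of degree at least $2g$.

\subsection{Reduction to nodal spectral curves}
For a geometrically integral curve $\Sigma$, let $\delta(\Sigma)$ be the difference between its arithmetic and geometric genera. Call a point $a\in\A$ \emph{essential} if $\Sigma_a$ is geometrically integral and $\codim a\leq\delta(\Sigma_a)$.

\begin{lemma}\label{nodal}
There are finitely many essential points, and their spectral curves are nodal.
\end{lemma}
\begin{proof}
This is the classical argument of Arbarello--Cornalba, Zariski and Harris; see \cite[Section 2]{DS} and \cite[3.B]{HM}. Let $S$ be the total space of $D$, and put $b=n\deg Q\geq4$. The space $\A\times H^0(D)$ of all spectral curves in $S$ has dimension $p_a-1+b$. Assume that $\Sigma_a$ is geometrically integral of geometric genus $\tilde g$. Let $\varphi:\widetilde\Sigma\to S$ be the normalization of a general member of the family $V=\overline{\{a\}}\times H^0(D)$.

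The tangent space of $V$ injects into the sections of the normal sheaf of $\varphi$ modulo torsion. That sheaf is $\mathcal N(-\mathrm{Ram}\,\varphi)$, where $\mathcal N=\omega_{\widetilde\Sigma}\otimes\varphi^*\omega_S^{-1}$ has degree $2\tilde g-2+b$. Since $h^0(\mathcal N)=\tilde g-1+b$, we get $\codim a\geq\delta(\Sigma_a)$. So essential points are generic points of the strata on which $\delta$ is constant, and they are finite in number.

If $a$ is essential, the tangent space of $V$ is all of $H^0(\mathcal N)$. As $\mathcal N$ has no base point, $\varphi$ is an immersion. The family $V$ is generically equisingular. Hence two tangent branches, or three branches through one point, would impose a linear relation on the values of all sections of $\mathcal N$ at two or three distinct points. This is impossible, because $\deg\mathcal N\geq2\tilde g+2$.
\end{proof}

\begin{proposition}\label{support}
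A point $a\in\A$ that is not essential is negligible for $\M^L(\pi)$, for every $\pi$. In particular it is negligible for $\M^L$ and $\M^{L,H}$.
\end{proposition}
\begin{proof}
Put $X=\M^L(\pi)$ and let $h:X\to\A(\pi)$ be the Hitchin map.

\emph{First case: $\Sigma_a$ is geometrically integral.} Let $a'\in\A(\pi)$ lie above $a$. The curve $\Sigma'=\Sigma'_{a'}$ is birational to $\Sigma_a$, so $\codim a'>\delta(\Sigma')$ by \eqref{dims}.

Let $\Fc$ be a torsion-free sheaf of rank one on $\Sigma'$, over an algebraically closed field. An embedded first order deformation of $\Sigma'$ given by a section of the normal bundle lying in the conductor ideal lifts locally to a deformation of $\Fc$ \cite[Section C]{FGS}. It then lifts globally, since $H^2(\mathcal End\,\Fc)=0$. The conductor has colength $\delta(\Sigma')$. Moreover the moduli space without conditions on determinant and trace is an \'etale quotient of $X\times\Pic^0(C)\times H^0(D)$, with base $\A(\pi)\times H^0(D)$. It follows that the images of $dh$, at all geometric points above $a'$, contain a common subspace of codimension at most $\delta(\Sigma')$.

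Some covector conormal to $\overline{\{a'\}}$ at $a'$ is therefore non-zero on this subspace. By the Chinese remainder theorem there is a function $f$ on $\A(\pi)$, defined over a neighbourhood of $a$, that vanishes at every $a'$ above $a$ and has such a covector as its differential there. As $X\to\A$ is proper, $f\circ h$ is smooth over a neighbourhood of $a$. We take $\widetilde X=X$ and $\widetilde X_0=\{f\circ h=0\}$.

\emph{Second case: $\Sigma_a$ is not geometrically integral.} Let $\mathfrak c$ be the space of characteristic polynomials of trace-free $n\times n$ matrices indexed by the points of $Q$. Taking residues gives a map $\A\to\mathfrak c$. Let $b$ be the image of $a$. Over an algebraic closure, the equation of $\Sigma_a$ has a monic factor of degree $j$ with $0<j<n$. The sum of its roots is a section of $K_C(Q)$. By the residue theorem, a sum of eigenvalues, $j$ from each point of $Q$, is zero. Hence $b$ is not the generic point of $\mathfrak c$.

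Let $\mathfrak t\subset\mathfrak r_Q$ be the space of diagonal matrices, and let $\mathfrak c'$ be its quotient by $\prod_{y\in\pi^{-1}Q}\mathfrak S_r$. The map $X\to\mathfrak c$ factors through the finite surjection $\mathfrak c'\to\mathfrak c$. We construct one variety for each point $b'\in\mathfrak c'$ above $b$, and take their disjoint union.

For each $y\in\pi^{-1}Q$, divide the $r$ coordinates at $y$ into blocks whose sizes are the multiplicities of the distinct eigenvalues at a geometric point above $b'$. Let $\mathfrak t^\circ\subset\mathfrak t$ be the open set on which, for each $y$, coordinates in different blocks are distinct. Let $\mathfrak S$ be the group that permutes the blocks of equal size at each $y$, keeping the order inside the blocks. It acts freely on $\mathfrak t^\circ$, so $\mathfrak u=\mathfrak t^\circ/\mathfrak S$ is smooth. A point of $\mathfrak t^\circ$ above $b'$ is constant on each block. Therefore $\mathfrak u$ has a unique point $b''$ above $b'$, and $k(b'')=k(b')$.

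Consider the variety of points $(E,\theta)\in X$ equipped, for each $y$, with a decomposition of $E_y$ into summands indexed by the blocks, of the corresponding dimensions, and with a full flag in each summand. We require the residue of $\theta$ to preserve these data and to have disjoint spectra on distinct summands of $E_y$. Let $\widetilde X$ be the quotient of this variety by the free action of $\mathfrak S$. The eigenvalues define a map $\widetilde X\to\mathfrak u$. It is smooth by Lemma \ref{polar}, since block diagonal, upper triangular matrices project linearly onto $\mathfrak t$. The map $\widetilde X\to X\times_{\mathfrak c'}\mathfrak u$ is projective. Its fibre at a field-valued point of $X$ above $b'$ is, up to nilpotents, a product of Weil restrictions of varieties of flags preserved by nilpotent endomorphisms. Such a variety has a rational point.

Now shrink $\mathfrak c$ around $b$. We may assume that the closure $V$ of $b''$ in $\mathfrak u$ is smooth with trivial normal bundle, and maps isomorphically onto the closure of $b'$. We may also assume that the closures of the various $b'$ are disjoint and make up the preimage of $\overline{\{b\}}$, and that $V$ is open in the preimage of $\overline{\{b\}}$ in $\mathfrak u$. Remove the rest of that preimage from $\mathfrak u$, and let $\widetilde X_0\subset\widetilde X$ be the preimage of $V$. The description of the fibres just given holds along $V$, and $V$ has positive codimension. So Definition \ref{negl} is satisfied.
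\end{proof}

Choose $x_0\in C(k)$ over which the spectral curves of all essential points are \'etale. Let $U\subset\A$ be the open set where $\Sigma_a$ is geometrically integral, nodal, and \'etale over $x_0$. By Lemma \ref{nodal} and Propositions \ref{criterion} and \ref{support}, it suffices to construct correspondences over $U$ whose $e_H$-parts are bijective at every point of $U$. Their closures will be the required isomorphisms.

\subsection{The endoscopic correspondence}
Let $U'\subset\A(\pi)$ be the preimage of $U$. Let $a'$ be a geometric point of $U'$ above $a$. The \'etale cover $\Sigma_a\times_CC'$ of $\Sigma_a$ is nodal, and its components are the $m$ curves $\sigma\Sigma'_{a'}$. So the non-empty geometric fibres of $U'\to U$ are free $G$-orbits. A point $a\in U$ is in the image exactly when $H\subset B(\Sigma_a)$.

By \eqref{dims}, the map $\nu:\Sigma'_{a'}\to\Sigma_a$ normalizes a set $W$ of $\delta_H$ nodes. The two preimages $w^\pm$ of $w\in W$ satisfy $w^+=\sigma_ww^-$ with $\sigma_w\neq1$ in $G$. They are the transversal intersection points of $\Sigma'_{a'}$ with its conjugates, so $W$ and its preimage form finite \'etale covers of $U'$. Put
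\[\tau_w=\Oc(w^+-w^-)\in\Pry(\Sigma'_{a'}).\]
The norm of $\tau_w$ to $C'$ has class $\sigma_w$. Hence any $\beta_w\in\Gamma$ in the same component as $\tau_w$ satisfies
\begin{equation}\label{classw}
\cl(\beta_w)=\sigma_w\neq1.
\end{equation}

The direct image of $W$ on $C$ is a divisor of degree $\delta_H$. Its class $\Theta\in\Pic(C)$ does not depend on $a'$, because $U'$ is open in an affine space. As $\deg D$ is even, $n$ divides $\delta_H$. Tensoring with an $n$-th root of $\Theta$ gives a $\Gamma$-equivariant isomorphism $\M^{L,H}\cong\M^{L\Theta,H}$ over $\A$.

Consider the pairs $(\Fc',\Fc)$, where $\Fc'\in\M^{L\Theta}(\pi)$ lies over $U'$ and $\Fc\subset\nu_*\Fc'$ is a subsheaf whose quotient is an invertible $\Oc_W$-module. At each $w\in W$ this amounts to a one-dimensional quotient of $\Fc'_{w^+}\oplus\Fc'_{w^-}$. Let $Z$ be the quotient by $G$ of the variety of such pairs. There are $\Gamma$-equivariant projective morphisms
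\[\M^{L\Theta,H}|_U\xleftarrow{\ p\ }Z\xrightarrow{\ q\ }\M^L|_U,\qquad p(\Fc',\Fc)=\nu_*\Fc',\quad q(\Fc',\Fc)=\Fc,\]
and $p$ is smooth with geometric fibres $(\BP^1)^W$. We set
\[z=q_*p^*:\h(\M^{L\Theta,H}|_U)\{\delta_H\}\longrightarrow\h(\M^L|_U).\]

\begin{lemma}\label{zz}
The composite ${}^tz\circ z$ is represented by the combination of graphs of translations whose geometric fibres are obtained by expanding $\prod_{w\in W}([\tau_w]-2+[\tau_w^{-1}])$.
\end{lemma}
\begin{proof}
The composite is the push-forward of the refined intersection class on $Z\times_{\M^L}Z$. Two sheaves $\Fc'$ giving rise to the same $\Fc$ differ by $\tau^\epsilon=\prod\tau_w^{\epsilon_w}$ for some $\epsilon\in\{0,\pm1\}^W$. The graphs of these translations have the dimension of the class in question. So the class is a combination of the graphs, and the multiplicities can be computed \'etale locally on $U$.

Let the family of curves have local equation $xy=t_w$ at $w$. We use the deformation theory of sheaves on nodal curves \cite{OS,CKV}. Near a sheaf $\Fc$, the space $\M^L$ is smooth over the scheme obtained from $U$ by adjoining a factorization $t_w=u_wv_w$ for each node $w$ at which $\Fc$ is not free. Since $\M^L$ is smooth at the sheaves that are free at no node, the $t_w$ are part of a system of coordinates. By \eqref{dims}, the image of $U'$ is the locus where $t_w=0$ for all $w\in W$.

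The divisors $\{t_w=0\}$ of $\M^L$ thus form a normal crossing divisor. The normalization $Z_w$ of $\{t_w=0\}$ is the $\BP^1$-bundle given by our construction for the single node $w$. Its two sections $s_w^\pm$, given by $\Fc'\mapsto\nu_*\Fc'(-w^\pm)$, map onto the double locus and are identified through $\tau_w$. As the divisor is principal, the immersion $Z_w\to\M^L$ has normal bundle $\Oc(-s_w^+-s_w^-)$.

Now $Z$ is the transversal fibre product of the $Z_w$. Hence $Z\times_{\M^L}Z$ is a disjoint union of smooth varieties indexed by $\epsilon$. The one indexed by $\epsilon$ is a bundle over the graph of $\tau^\epsilon$, with one factor $\BP^1$ for each $w$ such that $\epsilon_w=0$. Its excess bundle is the sum of the corresponding $\Oc(-s_w^+-s_w^-)$. The multiplicity is therefore $(-2)^{\#\{w\,:\,\epsilon_w=0\}}$.
\end{proof}

\begin{proposition}\label{fibres}
The morphism $e_Hz$ is bijective at every point $a\in U$.
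\end{proposition}
\begin{proof}
Fix $T$ of finite type over $k(a)$, and abbreviate $\CH_*(V\times T)$ to $\CH(V)$.

Suppose that $H\not\subset B(\Sigma_a)$. Then the source is zero, and there is $\beta\in B(\Sigma_a)^\perp\setminus H^\perp$. By \eqref{components} it lies in the identity component of $\Pry(\Sigma_a)$. So $1-\beta$ acts nilpotently on $e_H\CH(\M^L_a)$. It also acts bijectively, by Lemma \ref{unit}. Hence the target is zero too.

Suppose that $H\subset B(\Sigma_a)$. We show that, on $e_H$-parts, the operator of Lemma \ref{zz} is bijective and $z$ is surjective. Both are built from smooth pull-backs and proper push-forwards, so they commute with restriction and corestriction along finite field extensions. We may therefore localize at a prime $\ell\nmid s$, and replace $k(a)$ by the fixed field $F$ of a pro-$\ell$ Sylow subgroup of its Galois group.

Over finite extensions of $F$, all $G$-torsors are trivial. Thus $a$ lifts to $a'\in U'(F)$. The branches $w^\pm$ are rational over the residue field of each $w\in W$, because they lie in the fibre of a $G$-cover above $w$. We fix a labelling of the branches. Up to nilpotents, the fibre of $\M^{L\Theta,H}$ at $a$ is the fibre $Y$ of $\M^{L\Theta}(\pi)$ at $a'$. We now write $Z$ for the restriction of the bundle $p$ to $Y$.

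The operator of Lemma \ref{zz} is the action of a zero-cycle $\alpha$ on $\Pry(\Sigma'_{a'})$. We may take
\[\bar\alpha=\prod_w(\beta_w-2+\beta_w^{-1})=\prod_w\beta_w^{-1}(1-\beta_w)^2,\]
where $w$ runs over the geometric points of $W$. By \eqref{classw} and Lemma \ref{unit}, $\alpha$ is bijective on $e_H\CH(Y)$.

We turn to surjectivity. Every field-valued point $\Fc$ of $\M^L_a$ lifts to $Z$. Indeed, one can take for $\Fc'$ the sheaf $\nu^*\Fc/\text{torsion}$, twisted by $w^+$ at each $w\in W$ where $\Fc$ is not free. Hence $q_*:\CH(Z)\to\CH(\M^L_a)$ is surjective.

Let $F'/F$ be a finite extension and $J\subset W_{F'}$ an open and closed subscheme, of degree $|J|$ over $F'$. Let $Z_J\subset Z_{F'}$ be the locus where the chosen quotient is $\Fc'_{w^+}$ for all $w\notin J$. It is a bundle over $Y_{F'}$ with geometric fibres $(\BP^1)^{|J|}$. Pull-back to $Z_J$ followed by push-forward defines a $\Gamma$-equivariant map
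\[z_J:\CH(Y_{F'})\longrightarrow\CH(Z).\]
Let $\mathrm{Fil}^j\subset\CH(Z)$ be the sum of the images of all $z_J$ with $|J|\geq j$.

Stratify $Z$ by the number of nodes at which the quotient differs from $\Fc'_{w^+}$. Each stratum is a disjoint union of affine bundles over varieties $Y_{F'}$, each of them open in some $Z_J$. By localization and homotopy invariance,
\begin{equation}\label{fil}
\mathrm{Fil}^0=\CH(Z).
\end{equation}
On the other hand $q_*\mathrm{Fil}^{\delta_H}$ is the image of $z$. It remains to prove that
\begin{equation}\label{step}
q_*(e_H\mathrm{Fil}^j)\subset q_*(e_H\mathrm{Fil}^{j+1})\qquad\text{for }j<\delta_H.
\end{equation}

Let $|J|=j$, and let $O$ be a connected component of $W_{F'}\setminus J$. The bundle $Z_O\to Y_{F'}$ has two sections $s^\pm$, given by the quotients $\Fc'_{w^\pm}$ for $w\in O$. Let $\xi\in\CH(Y_{F'})$. By \eqref{fil} for $Z_O$, we can write
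\[s^+_*\xi-s^-_*\xi=s^+_*\xi_0+\sum z_{J'}(\xi_{J'}),\]
where the $J'$ are non-empty subschemes of $O$ over finite extensions of $F'$. Pushing forward to $Y_{F'}$ shows that $\xi_0=0$. Now pull this relation back to $Z_{J\cup O}=Z_J\times_{Y_{F'}}Z_O$ and push it to $\M^L_a$. The right-hand side lands in $q_*\mathrm{Fil}^{j+1}$. Put $\tau_O=\Oc(O^+-O^-)$, so that $\Fc'(-O^-)=(\Fc'\otimes\tau_O)(-O^+)$. The left-hand side then becomes $q_*z_J((1-\tau_O)\xi)$.

The degree $|O|$ is a power of $\ell$, hence prime to $m$. So the norm of $\tau_O$ to $C'$ has class $\sigma_w^{|O|}\neq1$, for $w\in O$. By Lemma \ref{unit}, $1-\tau_O$ is bijective on $e_H\CH(Y_{F'})$. This proves \eqref{step}.
\end{proof}

The closure of $z$ is a $\Gamma$-invariant cycle, so Theorem \ref{large}(1) follows.

\subsection{Independence of $d$}
Let $s=n$, $d'=\deg L'$ and $j=d-d'$. After tensoring with a line bundle of degree zero, we may assume that $L=L'(jx_0)$. Choose $x'\in C'$ above $x_0$, and for each $\sigma\in G$ choose $\beta_\sigma\in\Gamma$ with $\cl(\beta_\sigma)=\sigma$.

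For $a'\in U'$, the curve $\Sigma'_{a'}$ has $n$ geometric points $y$ above $x_0$. If $y$ lies above $\sigma x'$, put
\[\mathcal L_y=\Oc(jy)\otimes\beta_\sigma^{-j}.\]
Its norm to $C'$ differs from $\Oc(jx')$ by an element of the identity component of $\ker(\Nm)$. Hence all the $\mathcal L_y$ carry a given piece $\N'\cong\M^{L',H}$ of $\M^{L'}(\pi)$ to the same piece $\N\cong\M^{L,H}$ of $\M^L(\pi)$. The sum of their graphs is a correspondence $\psi$ from $\N'$ to $\N$ over $U$, which commutes with $H^\perp$.

On the fibres, ${}^t\psi\circ\psi$ and $\psi\circ{}^t\psi$ act by the zero-cycle $\alpha=\sum_{y,y'}[\mathcal L_y\otimes\mathcal L_{y'}^{-1}]$. Here $\bar\alpha$ lies in $\BZ[H^\perp]$ and has degree $n^2$. By \ref{prym}, $\alpha$ acts on $H^\perp$-invariants as $n^2$ plus a nilpotent operator. So $\psi$ is bijective on $H^\perp$-invariants at every point of $U$.

For $\sigma\in G$, the automorphism $\sigma\beta_\sigma^{-d}$ preserves $\N$ and induces $\beta_\sigma^{-d}$ on $\M^{L,H}$. The same holds for $\N'$ and $d'$. On $H^\perp$-invariants, the definition of $\mathcal L_y$ gives $\sigma\psi\sigma^{-1}=\beta_\sigma^j\psi$, that is,
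\[(\sigma\beta_\sigma^{-d})\circ\psi=\psi\circ(\sigma\beta_\sigma^{-d'}).\]
Thus $\psi$ intertwines the two actions of $\Gamma/H^\perp$, up to an automorphism of this cyclic group. The idempotent $e_H$ projects onto the faithful characters of $\Gamma/H^\perp$, so it commutes with $\psi$. Therefore $e_H\psi$ is bijective at every point of $U$, which proves Theorem \ref{large}(2).\qed

\section{Proof of Theorem \ref{sharp}}\label{sec5}
We take $k=\BC$, $D=K_C$ and $s=n$. The direct image of $\h(X)$ to the point is the motive with compact supports $M^c(X)$. Its class is the image of $[X]$ in the Grothendieck ring of Chow motives \cite{Bo}. For a finite group $\Delta$ of invertible order, $M^c(X/\Delta)=M^c(X)^\Delta$. So if $n$ is invertible in $R$, the equality follows from Theorem \ref{main}(2).

For the converse we may pass to a residue field, and assume that $R$ is a field of characteristic $\ell$ dividing $n$.

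\subsection{Quotients by abelian groups}
The following facts are standard; compare \cite[Section 5]{Lo2}.

\begin{lemma}\label{quotient}
Let a finite abelian group $\Delta$ act on a quasi-projective variety $X$.
\begin{enumerate}
\item For an equivariant vector bundle $V\to X$ of rank $j$, one has $[V/\Delta]=\BL^j[X/\Delta]$.
\item If $X$ is smooth and $\widetilde X\to X/\Delta$ is a projective resolution of singularities, then $[\widetilde X]\equiv[X/\Delta]$ modulo $\BL$ in $K_0(\Var_\BC)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) After stratifying we may assume that the stabilizer $\Delta_0$ is constant. Characters of $\Delta_0$ extend to $\Delta$, so each isotypical component of $V$ descends to $X/\Delta$ after a twist. After stratifying further, $V$ is a sum of equivariant line bundles. By induction we may assume $j=1$, with constant stabilizer. Then $V/\Delta$ is a line bundle on $X/\Delta$.

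(2) By spreading out, it suffices to show that the fibre over each point $x\in X/\Delta$ has class $1$ modulo $\BL$ in $K_0(\Var_{k(x)})$. By weak factorization, this can be checked for any one resolution of a neighbourhood of $x$.

Let $\Delta_0$ be the inertia group above $x$. Choose $\Delta$-semi-invariant functions $x_1,\dots,x_j$ cutting out $X^{\Delta_0}$ transversally near the points above $x$. Take a basis of the lattice of $\Delta_0$-invariant Laurent monomials in the $x_i$, and multiply each basis element by a semi-invariant unit so as to make it $\Delta$-invariant. This defines a map from a neighbourhood of $x$ to the toric variety $\BA^j/\Delta_0$. The map is smooth at $x$, since $X/\Delta_0\to X/\Delta$ is \'etale there and the units can be absorbed in the $x_i$ \'etale locally.

Pull back a toric resolution. The fibre over $x$ is a disjoint union of split tori, indexed by the interior cones of a subdivision of a cone. The dimension of each torus is the codimension of its cone. Modulo $\BL$ the class of the fibre is $\sum(-1)^{\mathrm{codim}}=1$.
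\end{proof}

\subsection{An additive invariant of Hodge lattices}
Let $\widetilde C\to C$ be the cover with group $\widetilde G=H_1(C,\BZ/n)$, and let $\Lambda=H^1(\widetilde C,\BZ)$. We identify the group $\Lambda$ with $H_1(\widetilde C,\BZ)$, and $\Gamma$ with the character group of $\widetilde G$. Thus $\Lambda_\BC=\bigoplus_{\chi\in\Gamma}\Lambda_\chi$. For a cyclic subgroup $H\subset\Gamma$ with associated cover $C'$, we have $H^1(C',\BC)=\bigoplus_{\chi\in H}\Lambda_\chi$. Let $\mathcal T_H$ be the Tannakian category of rational Hodge structures generated by $H^1(C',\BQ)$.

For a simple closed curve $c$ on $C$, put $N_c(x)=\sum(x\cdot\tilde c)\,\tilde c$, the sum being over the components $\tilde c$ of its preimage in $\widetilde C$. Up to a scalar, $N_c$ is the logarithm of a lift of a power of the Dehn twist about $c$. Since $C$ is very general, $N_c$ lies in the Lie algebra of the Mumford--Tate group of $\Lambda$ \cite[Proposition 7.5]{De}. The monodromy of $\Lambda$ was studied by Looijenga \cite{Lo1}, but we need only the elementary facts below.

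Suppose that $c$ separates $C$ into two pieces of positive genus. Correspondingly $\widetilde G=\widetilde G_1\times\widetilde G_2$. The lifts of $c$ are disjoint, so they span a primitive sublattice $\Lambda_c$. The relations between them are generated by the boundaries of the complementary regions. Hence the choice of a lift $\tilde c$ gives
\begin{equation}\label{lattice}
\Lambda_c\cong\BZ[\widetilde G]/(\nu_1,\nu_2),\qquad\nu_i=\sum_{\sigma\in\widetilde G_i}\sigma.
\end{equation}
The image of $N_c$ on $\Lambda_\BQ$ is $\Lambda_c\otimes\BQ$. In particular, the component $\tilde c_\chi$ and the restriction of $N_c$ to $\Lambda_\chi$ are non-zero exactly when $\chi$ is non-trivial on both sides of $c$.

\begin{lemma}\label{monodromy}
Let $V\in\mathcal T_H$, and let $\chi\in\Gamma\setminus H$ have order $\ell$. The image of any morphism of Hodge structures $V\to\Lambda_\BQ$ has zero projection to $\Lambda_\chi$.
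\end{lemma}
\begin{proof}
We first find a separating curve $c'$ such that $H$ is trivial on one side and $\chi$ is non-trivial on both. We may enlarge $H$ so that it is generated by an element $\gamma$ of order $n$ and still does not contain $\chi$. Write the pairing additively and identify $\Gamma[\ell]$ with $\Gamma/\ell$. The images $\bar\gamma$ and $\bar\chi$ in $\Gamma/\ell$ are linearly independent. The solutions of
\[\langle\bar\gamma,\bar\eta\rangle=\langle\bar\chi,\bar\eta\rangle=1\]
form an affine space of dimension $2g-2\geq2$, and at most one of them lies in the span of $\bar\gamma$ and $\bar\chi$. Choose a solution outside this span, and lift it to $\eta\in\Gamma$ with $\langle\gamma,\eta\rangle=1$. Then $\chi$ lies neither in the hyperbolic plane spanned by $\gamma$ and $\eta$ nor in its orthogonal. The mapping class group surjects onto $\mathrm{Sp}_{2g}(\BZ/n)$, so this splitting of $\Gamma$ comes from a curve $c'$.

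Next, $\Lambda_\chi$ is irreducible under the operators $N_c$. Indeed, $\chi$ is trivial on a subsurface $S$ of genus $g-1$ with one boundary component. By non-degeneracy of the intersection form and a dimension count, $\Lambda_\chi\cong H_1(S,\BC)$. For $c\subset S$, the operator $N_c$ acts on this space as a non-zero multiple of $x\mapsto(x\cdot c)\,c$, and these operators have no common invariant subspace other than $0$ and the whole space.

The image of $V$ is stable under all $N_c$. It is killed by $N_{c'}$, because $N_{c'}$ acts as zero on $H^1(C')$ and hence on every object of $\mathcal T_H$. Its complexified projection to $\Lambda_\chi$ has the same two properties. Since $N_{c'}$ is non-zero on $\Lambda_\chi$, this projection is zero.
\end{proof}

Fix $c$ and $\tilde c$ as in \eqref{lattice}. An endomorphism $u$ of the Hodge structure $\Lambda$ commutes with $N_c$, so it preserves $\Lambda_c$. Write $u(\tilde c)=x\tilde c$ with $x\in\BZ[\widetilde G]$. Let $\varepsilon(u)\in\BZ/\ell$ be the sum of the coefficients of $x$. It is well defined by \eqref{lattice}, it is additive in $u$, and $\varepsilon(1)=1$.

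Suppose that $u$ factors through a lattice $V$ with $V_\BQ\in\mathcal T_H$. There are at least $(\ell^2-1)^2$ characters of order $\ell$ that are non-trivial on both sides of $c$, so one of them, say $\chi$, is not in $H$. Lemma \ref{monodromy} gives $\chi(x)=0$. Reducing modulo $1-\zeta_\ell$ we find $\varepsilon(u)=0$.

Let $\mathcal H$ be the category of finite direct sums of torsion-free pure integral Hodge structures, with morphisms tensored by $R$ and idempotents split. For $V\in\mathcal H$, let $\lambda(V)$ be the rank of the bilinear form
\[\Hom_{\mathcal H}(V,\Lambda)\times\Hom_{\mathcal H}(\Lambda,V)\longrightarrow R,\qquad(u,v)\longmapsto\varepsilon(u\circ v).\]
It is additive for direct sums, so it defines a homomorphism $\lambda:K_0(\mathcal H)\to\BZ$ on the split Grothendieck group. It is non-negative on objects and depends only on the part of weight one. We have shown that
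\begin{equation}\label{lambda}
\lambda(\Lambda)\geq1,\qquad\lambda(V)=0\ \text{ for every lattice $V$ with }V_\BQ\in\mathcal T_H.
\end{equation}

\subsection{End of proof}
Integral cohomology modulo torsion defines a map $K_0(\CHM(\BC,R))\to K_0(\mathcal H)$. The target is graded by the weight, and $\BL$ acts on it as an automorphism of degree two. So every $\BL^i-1$ acts injectively. It is therefore enough to prove that $\lambda$ takes different values on $\BL^{-j}[\M^L]$ and $\BL^{-j}[\M^{L'}/\Gamma]_{\mathrm{st}}$, where $2j=\dim\M^L$.

Scaling the Higgs field gives an action of $\BG_m$ that commutes with $\Gamma$. Let $X\subset\M^L$ and $X_H\subset\M^{L',H}$ be the fixed loci, which are smooth and projective. The Bia{\l}ynicki-Birula cells cover the moduli spaces. Locally over the fixed loci they are equivariantly isomorphic to vector bundles. The rank of these bundles is half the ambient dimension, because the symplectic form has weight one. Lemma \ref{quotient}(1) gives
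\[\BL^{-j}[\M^L]=[X],\qquad\BL^{-j}[\M^{L'}/\Gamma]_{\mathrm{st}}=\sum_H\sum_{H'\subset H}\mu(|H/H'|)\,[X_H/H'^\perp].\]

We first show that $\lambda$ vanishes on each $[X_H/H'^\perp]$. The group $K_0(\Var_\BC)$ is generated by smooth projective varieties, so $\lambda$ vanishes on $\BL\cdot K_0(\Var_\BC)$ for reasons of weight. By Lemma \ref{quotient}(2), we may replace $X_H/H'^\perp$ by a resolution. Quotient singularities are rational, so the rational $H^1$ of this resolution is $H^1(X_H,\BQ)^{H'^\perp}$. Up to a Tate twist, this is a direct summand of
\[H^*(\M^{L',H},\BQ)^{H^\perp}=H^*(\M^{L'}(\pi),\BQ)^\Gamma.\]
The quotient $(\M^{L'}(\pi)\times T^*\Pic^0(C))/\Gamma$ is the moduli space of all stable Higgs bundles of rank $r$ and degree $\deg L'$ on $C'$. Its cohomology contains the group above as a summand. By Markman's theorem \cite{Ma}, it is generated by the K\"unneth components of the Chern classes of a universal bundle, so it lies in $\mathcal T_H$. The vanishing now follows from \eqref{lambda}.

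Finally we show that $\widetilde C$ is a connected component of $X$. Choose $i_0$ with $0<i_0<n$ and $n-i_0\equiv d$ modulo $n$. Consider the fixed points $E=L_1\oplus\dots\oplus L_n$ for which $\theta:L_i\to L_{i+1}\otimes K_C$ is an isomorphism when $i\neq i_0$ and has a single simple zero $y$ when $i=i_0$. The degrees of the $L_i$ are strictly decreasing, so these Higgs bundles are stable. They form an open and closed subset of $X$, parametrized by the pairs $(y,L_1)$ with
\[L_1^n\cong L\otimes K_C^{n(n-1)/2}\bigl(-(n-i_0)y\bigr).\]
The degree of the right-hand side is divisible by $n$, and $n-i_0$ is prime to $n$. So this curve is isomorphic to the pull-back of multiplication by $n$ on $\Pic^0(C)$ along an Abel--Jacobi map, which is $\widetilde C$. It follows that $\lambda([X])\geq\lambda(\Lambda)\geq1$, and Theorem \ref{sharp} is proved.\qed

\end{document}
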